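\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Random walks on interacting planar maps\\ and Liouville Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
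Weight cubic planar maps, the duals of triangulations, by an arbitrary bounded interaction of finite range. We show that if the interaction is weak enough, then the random walk on the resulting infinite map converges to $\sqrt{8/3}$-Liouville Brownian motion. The convergence is quenched, includes the time parametrization, and takes place in an asymptotically harmonic embedding. No exact enumeration or mating-of-trees bijection is known for these models.

The main new ingredient is an exact form of universality at the discrete level. After small pieces have been contracted, the interacting map and the uniform map have \emph{the same law}. Each is therefore a local modification of the other.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Liouville quantum gravity (LQG) is expected to describe large random planar maps regardless of their microscopic definition. Likewise, Liouville Brownian motion (LBM), the diffusion constructed in \cite{GRV16,Ber15}, is expected to describe random walks on them. The first theorem of this kind concerned mated-CRT maps, which are cut out of an LQG surface. Gwynne, Miller and Sheffield \cite{GMS21,GMS22} showed that the walk on these maps converges to Brownian motion up to a time change, and Berestycki and Gwynne \cite{BG22} identified the time change. For the uniform infinite planar triangulation (UIPT), a comparison with mated-CRT maps \cite{GHS20} gives the spectral dimension and the displacement exponent \cite{GM21,GH20}, but it loses logarithmic factors.

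Combinatorial models have been reached recently. Holden \cite{Hol26} proved convergence of the Tutte embedding of tree-weighted maps, and of their random walk up to a time change; see \cite{HY26} for other embeddings. The preprints \cite{OAI26a,OAI26b} obtain LBM for tree-weighted and critical FK--Ising maps. For uniform triangulations, see \cite{HS23} on the Cardy embedding and the preprint \cite{HWWM26} on circle packings.

All of these results concern exactly solvable models. An arbitrarily small change in the weights destroys the bijections on which they rest. One example is to give each hexagonal face of a cubic map the weight $e^\beta$, a curvature weight of the kind studied in \cite{KSW96}. Holden notes that her method should extend to other maps encoded by i.i.d.\ walks, such as the UIPT, and that new ideas are needed beyond that class \cite[Section 1.3]{Hol26}.

In this paper we prove convergence to LBM for \emph{every} sufficiently weak finite-range perturbation of the uniform measure on cubic maps. To our knowledge this is the first such result for a class of maps without exact solvability.

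\subsection{Setup}

\paragraph{Interacting cubic maps.} A planar map is \emph{cubic} if all its vertices have degree $3$. Loops and multiple edges are allowed, maps are rooted at a half-edge, and $|M|$ is the number of vertices of $M$. Fix $R_0$, and let $B(M,v)$ be the submap formed by the edges with an endpoint within distance $R_0$ of $v$. An \emph{interaction of range $R_0$} is any function $\Phi(M,v)\in[-1,1]$ which depends only on $B(M,v)$ pointed at $v$. For $\beta\in\mathbb R$, consider the probability measure on finite cubic maps proportional to
\begin{equation}\label{model}
|M|^2\,g^{|M|}\exp\Big(\beta\sum_v\Phi(M,v)\Big),\qquad g<g_c ,
\end{equation}
where $g_c$ is the radius of convergence. This is a mixture of the fixed-size Gibbs measures, and the factor $|M|^2$ makes the size diverge as $g\uparrow g_c$. For small $|\beta|$ we show in Proposition~\ref{prop-inf} that \eqref{model} has a local limit $\cM_\beta$ as $g\uparrow g_c$. The map $\cM_0$ is the dual of the type I UIPT.

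\paragraph{Coarse maps.} We call an infinite planar map \emph{one-ended} if each finite connected submap has exactly one face containing infinitely many vertices. The submap \emph{encloses} whatever lies in its other faces. Suppose that some edges of a one-ended map are declared open. A \emph{cluster} is a component of the open subgraph, possibly a single vertex. Assume that clusters are finite and that each vertex is enclosed by finitely many of them. Contract each unenclosed cluster, together with everything it encloses, to a point. We call the result the \emph{coarse map}. Its edges, the \emph{coarse edges}, are the closed edges which are not enclosed. The cluster of a coarse vertex is its \emph{skeleton}, and the whole contracted submap is its \emph{content}.

\paragraph{Liouville Brownian motion.} Let $\gamma=\sqrt{8/3}$. Let $h$ be the circle average embedding of a $\gamma$-quantum cone \cite{DMS21}, with area measure $\mu_h$. LBM is the time change of planar Brownian motion with Revuz measure $\mu_h$. We write $P^h_z$ for its law from $z$, given $h$.

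\subsection{Main results}

Let $d_{\rm Prok}$ be the Prokhorov distance induced by the local uniform metric on curves $[0,\infty)\to\CC$.

\begin{thm}\label{thm-main}
For each $R_0$ there is $\beta_0>0$ such that the following holds for every interaction of range $R_0$ and every $|\beta|\le\beta_0$. There are constants $m_\ep\asymp\ep^{-1}$ and, for each $\ep>0$, a coupling of $\cM_\beta$ with $h$ and a map $\phi_\ep$ from the vertices of $\cM_\beta$ to $\CC$, with the following properties. For each disk $B$ centered at $0$, in probability as $\ep\to0$:
\begin{enumerate}[(i)]
\item $\ep\sum_v\delta_{\phi_\ep(v)}\to\mu_h$ vaguely, and the maximal length of an embedded edge with an endpoint in $B$ tends to $0$.
\item Let $\psi_\ep$ be the Tutte embedding which is discrete harmonic on $\phi_\ep^{-1}(B)$ and equals $\phi_\ep$ elsewhere. Then $\max_v|\psi_\ep(v)-\phi_\ep(v)|\to0$.
\item Let $X$ be simple random walk on $\cM_\beta$ from $v$, and let $P^\ep_v$ be the quenched law of the linear interpolation of $t\mapsto\phi_\ep(X_{m_\ep t})$. Then
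\[
\ep\sum_{v:\,\phi_\ep(v)\in B}d_{\rm Prok}\big(P^\ep_v,P^h_{\phi_\ep(v)}\big)\to0 .
\]
\end{enumerate}
\end{thm}

The link between $\cM_\beta$ and LQG is provided by our second theorem.

\begin{thm}\label{thm-coupling}
For all $R_0$ and $m$ there is $\beta_0>0$ such that the following holds for every interaction of range $R_0$ and every $|\beta|\le\beta_0$. One can open a random set of edges of $\cM_0$, by a rule which does not involve the root, in such a way that:
\begin{enumerate}[(i)]
\item If the content of each coarse vertex is replaced by an independent sample from a suitable law depending only on its degree, then the resulting map has the law of $\cM_\beta$, up to the choice of root.
\item Let $S_v$ be the total size of the old and new skeletons of the coarse vertex whose old skeleton contains $v$, and let $S_v=0$ if there is none. Then $\sup_v\EE[S_v^m\mid\cM_0]$ is bounded by a deterministic constant.
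\end{enumerate}
\end{thm}

\begin{remark}
We note three limitations. As in \cite{BG22}, we do not show that $\ep m_\ep$ converges. Part (iii) of Theorem~\ref{thm-main} covers all but a vanishing fraction of the starting vertices, rather than all of them. Finally, we take the infinite-volume limit through \eqref{model}, and do not prove local convergence along every sequence of fixed sizes.
\end{remark}

\subsection{Outline}

In Section~\ref{sec-inf} we expand the interaction into clusters with small positive weights. Contracting them turns $\cM_\beta$ into an infinite Boltzmann map with a few vertices of degree other than $3$. This is a gasket decomposition of a stuffed map, in the spirit of \cite{BBG12,Bor14}.

Section~\ref{sec-coupling} contains the main idea. A Boltzmann map stays Boltzmann if we contract the regions explored by a sparse Poisson family of peeling processes. A process which stops on reaching perimeter $k$ usually creates a vertex of degree exactly $k$. Its intensity therefore controls the density of such vertices, and a fixed point theorem lets us match all these densities in $\cM_0$ and $\cM_\beta$ at once. We peel along random walks, as in \cite{BC13}, since this gives cluster bounds which are uniform in the underlying map. The theorem can be viewed as a probabilistic counterpart of changes of variables in matrix models \cite{GS14}.

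In Section~\ref{sec-compare} we couple $\cM_0$, and hence $\cM_\beta$, with LQG. As in \cite{GHS20} we use a strong approximation of the encoding walk, and as in \cite{Hol26} we use one whose error on an interval is governed by the length of that interval. We show that the resulting distortion has high moments at a fixed point of the plane.

In Section~\ref{sec-limit} we identify the limit. We do not use the ergodic theorem of \cite{GMS22}. We take subsequential limits of the Dirichlet energy by the variational methods of \cite{DM86,FM92}, and a zero-one law for the germs of the Gaussian free field (GFF) shows that the limiting conductivity is a constant scalar.

\section{Preliminaries}

\subsection{Basic notation}

The letters $C,c$ denote positive constants which may change from line to line. We write $B_r(z)$ for a Euclidean disk, $B_r=B_r(0)$ and $\DD=B_1$. An event has \emph{polynomially high probability} as $\delta\to0$ if its complement has probability $O(\delta^c)$. The \emph{hull} $\overline B_R$ of a one-ended map consists of the edges with an endpoint within distance $R$ of the root, together with everything they enclose.

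\subsection{Background on Boltzmann maps and peeling}

We state the theory of \cite{Bud16} in dual form, with weights $q=(q_k)_{k\ge1}$ on vertices of degree $k$. We always have $q_3>0$. A \emph{piece} is a finite connected rooted map with $\ell\ge1$ dangling half-edges, called \emph{legs}, all in one face. We call $\ell$ its \emph{perimeter}. We write $P\subset G$ if $G$ is obtained by filling in that face, where legs may be glued to each other. Let $W_\ell[q]$ be the total weight of the finite fillings of a face with $\ell$ legs. A one-ended random map $G$ is \emph{Markovian with weights $q$} if, for some constants $C_\ell$ and all pieces $P$,
\[
\PP[P\subset G]=C_\ell\prod_{v\in P}q_{\deg v}.
\]
The law of the exterior of a piece then depends only on $\ell$. \emph{Peeling} a leg reveals a new vertex of degree $k$ with probability $q_kC_{\ell+k-2}/C_\ell$. Otherwise the leg is glued to another leg, and the finite side is filled in. This swallows $i$ further legs with probability $2W_iC_{\ell-i-2}/C_\ell$. In peeling \emph{by layers}, round $R+1$ peels those legs left at the end of round $R$ which have not disappeared in the meantime.

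Call $q$ \emph{admissible} if all $W_\ell[q]$ are finite. This agrees with the definition in \cite{Bud16}, by \cite{BCM19}. We use the following facts about admissible weights.
\begin{enumerate}[({B}1)]
\item \cite{Bud16} There are $c_+>2$ and $r\in(-1,1)$ such that $W_\ell\le c_+^\ell$ and such that
\[
\nu(k-2)=q_kc_+^{k-2}\quad(k\ge1),\qquad \nu(-i-2)=2W_ic_+^{-i-2}\quad(i\ge0)
\]
defines a probability measure on $\mathbb Z$. In particular $c_+\le1/q_3$. The strict descending ladder heights of the $\nu$-walk have generating function $1-\sqrt{(1-s)(1+rs)}$. Their renewal function $\fh$ is given by
\begin{equation}\label{renewal}
\textstyle\sum_\ell\fh(\ell)s^\ell=s(1-s)^{-3/2}(1+rs)^{-1/2}.
\end{equation}
\item \cite{Bud16} The $\nu$-walk either drifts to $-\infty$ or oscillates. In the second case $q$ is \emph{critical}, and there is a Markovian map with $C_\ell\propto c_+^\ell\fh(\ell)$, the \emph{infinite Boltzmann map}.
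\item $\partial W_\ell/\partial q_k\le c_+^{\ell+k}$. Indeed, by the cylinder formula \cite[Section 3.2]{Eyn16}, this derivative is $k^{-1}\sum_{d=1}^kd\,[z^d]x(z)^\ell\,[z^d]x(z)^k$, where $x(z)=x_0+x_1(z+z^{-1})$ has non-negative coefficients and $x(1)=c_+$.
\item If $q$ is critical, the number of edges has infinite second moment under the weights defining $W_\ell$, for $\ell\ge2$. If $q$ is not critical, $u\ge0$, and $q_k+u_k=O(s^k)$ for some $s<1/c_+$, then $q+xu$ is admissible for small $x>0$. Both follow from the branching process criterion of \cite{Mie06}, the second by the implicit function theorem.
\end{enumerate}

\begin{lem}\label{lem-crit}
Let $G$ be Markovian with weights $q$. Suppose either that $q$ is critical, or that the ball of radius $R$ has at most $R^C$ edges with probability tending to $1$. Then $q$ is critical and $G$ is the infinite Boltzmann map.
\end{lem}
\begin{proof}
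The peeling probabilities sum to one. So $q$ is admissible, and $C_\ell c_+^{-\ell}$ is a positive harmonic function for the $\nu$-walk killed on leaving $\mathbb N$. Such functions are classified in \cite{Don98}. If the walk oscillates, the function is a multiple of $\fh$. Otherwise $\omega^k\nu(k)$ is a probability measure for some $\omega>1$. The perimeter is then the corresponding walk, which has positive drift, conditioned on the non-null event that it stays positive.

In the latter case the perimeter after $n$ steps is eventually at least $cn$, while the first $n$ steps remove $(C+o(1))n$ legs. Each round of peeling by layers thus eventually multiplies the number of steps by at least a fixed constant greater than $1$. Hence balls grow exponentially.
\end{proof}

Let $p_k$ be the probability that the root vertex of an infinite Boltzmann map has degree $k$.

\begin{lem}\label{lem-peel}
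There are universal constants $\delta_0,c,C>0$ such that the following holds if $p_3\ge1-\delta_0$.
\begin{enumerate}[(a)]
\item The law $(p_k)$ determines $q$. Moreover $r\in[0.4,0.5]$ and $\nu(-2)\ge c$.
\item A peeling step from perimeter $\ell$ reveals a new vertex of degree $k$ with probability at most $Cp_k$. On average it swallows at most $C\ell p_k$ such vertices.
\item Peel from the root vertex, in any way, until the perimeter is at least $j\ge4$. The mean number of steps is at most $Cj^2$. The final perimeter equals $k>j$ with probability at most $C\sum_{d=1}^{j-1}d\,p_{k-j+d+2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Harmonicity of $\fh$ at $2$ and at $1$ gives
\[
p_k=\nu(k-2)\frac{\fh(k)}{\fh(2)},\qquad \sum_kp_kf_k(r)=1,\qquad f_k(r):=\frac{\fh(2)\fh(k-1)}{\fh(k)}\in[0,2].
\]
The function $f_3(r)=2(3-r)^2/(15-6r+3r^2)$ has negative derivative on $(-1,1]$ and equals $1$ at $2\sqrt3-3$. So $r$ is close to this value. There \eqref{renewal} gives $\fh(\ell)\asymp\sqrt\ell$ and $|\partial_r\fh(\ell)|\le C\sqrt\ell$, whence $|f_k'|\le C$. For small $\delta_0$ the equation for $r$ therefore has only one solution. Thus $(p_k)$ determines $r$, and then $\nu$ on $[-1,\infty)$. Harmonicity at $3$ gives $\nu(-2)=2c_+^{-2}$ as a function of $(p_k)$ which is continuous at $p_3=1$. This proves (a).

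For (b), we have $\nu(k-2)\fh(\ell+k-2)/\fh(\ell)\le Cp_k$. By (B3), the mean number swallowed is at most $\sum_{i<\ell}2c_+^{-i-2}q_k\,\partial W_i/\partial q_k\le2\ell\,\nu(k-2)$.

For (c), regard the root vertex as the result of a step from perimeter $2$. The perimeter is an $\fh$-transform of the $\nu$-walk. So its mean number of visits to $j-d$ before stopping is at most that of the $\nu$-walk started at $j-d$ and stopped on entering $[j,\infty)$. Split this walk at the first time of its maximum. The mean becomes a sum of $d$ products of two ladder renewal masses, and each product is at most $1/\nu(-2)$. Hence the mean is at most $Cd$. Now sum over $d$ and use (b).
\end{proof}

\subsection{Background on Liouville quantum gravity and SLE}

Let $\eta$ be a whole-plane space-filling SLE$_6$, independent of $h$ and parametrized by $\mu_h$. Let $t_z$ be the time at which it hits $z$. Its boundary length process $Z=(L,R)$ is a Brownian motion with correlation $1/2$ \cite{DMS21}. For a real function $X$ put
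\[
d_X(s,t)=X_s+X_t-2\inf\nolimits_{[s,t]}X .
\]
The relation $\eta(s)=\eta(t)$ is generated by $\{d_L=0\}$ and $\{d_R=0\}$. The curve does not visit the interior of a segment $\eta(I)$ at times outside $I$. The increments of $Z$ on $I$ are determined by this segment and the field near it. We also use the following facts.
\begin{enumerate}[({L}1)]
\item \cite[Lemma 2.4]{BG22}, \cite[Proposition 3.4, Remark 3.9]{GHM20} Fix $\zeta>0$. With polynomially high probability as $\delta\to0$, with an exponent independent of $\zeta$, each segment of mass in $[\delta,2\delta]$ which meets $B_{3/4}$ has diameter $d\le\delta^{1/7}$ and area at least $\delta^\zeta d^2$.
\item \cite[Lemma A.1]{BG22} Almost surely $\mu_h(B_r(z))\le Cr^{1/20}$ for $r\le1$, locally uniformly in $z$, with $C$ random.
\item Let $z_0=1/2$. With polynomially high probability as $s\to0$, we have $|t_{z_0}|\le1/s$ and $B_s(z_0)\subset\eta([t_{z_0}-s^c,t_{z_0}+s^c])$. This follows from \cite[Proposition 6.2]{HS18}, the estimate of \cite{GHM20} just cited, and polynomial bounds for the mass of disks \cite{GHS19}.
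\item \cite[Lemma 2.3]{BG22} The law of $(h,\eta)$ is invariant under multiplying $\mu_h$ by a constant and then applying a random dilation.
\item \cite[Lemma 2.4]{GMS19} The unparametrized curve is a function of an auxiliary GFF, and its segments in $B_r(z)$ are determined by that field in $B_{2r}(z)$.
\end{enumerate}
Finally, LBM is conservative, $P_z^h$ is continuous in $z\neq0$, and its Dirichlet form on $L^2(\mu_h)$ is $\frac12\int|\nabla u|^2$ \cite{GRV16,GRV14}. The domain consists of the quasi-continuous $u\in L^2(\mu_h)$ with $\nabla u\in L^2$. Points are polar, so the set $\mathcal C$ of smooth compactly supported functions which are constant near $0$ is a core \cite[Theorem 6.2.1]{FOT11}.

\section{The infinite interacting map}\label{sec-inf}

Write $e^{\beta\Phi(M,v)}=e^{-|\beta|}(1+x_v)$ with $0\le x_v\le e^{2|\beta|}-1$, and absorb $e^{-|\beta|}$ into $g$. Given the map, declare each vertex $v$ \emph{active} independently with probability $x_v/(1+x_v)$. Open the edges of $B(M,v)$ for all active $v$.

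\begin{prop}\label{prop-inf}
If $|\beta|$ is small enough, depending on $R_0$, then \eqref{model} has a local limit $\cM_\beta$, jointly with its active vertices. The limit is unimodular and one-ended, and its coarse map is well defined. Let $\PP^*$ be its law given that the root edge is coarse. Under $\PP^*$:
\begin{enumerate}[(a)]
\item The coarse map is an infinite Boltzmann map. Given this map, the contents are independent, with laws depending only on the degrees.
\item The content at the root is a bare vertex, with probability tending to $1$ as $\beta\to0$.
\item $\EE^*|\overline B_R|\le CR^5$ for a universal constant $C$.
\end{enumerate}
\end{prop}
\begin{proof}
\textit{Step 1: the weights of the coarse map.}
If $v$ is active, then $x_v$ can be read off from its cluster. So the weight of a map with a set of open edges is a product over its clusters $K$ of factors $g^{|K|}w(K)$. A bare vertex has $w=1$. All other clusters have $0\le w(K)\le\theta^{|K|}$, where $\theta\to0$ as $\beta\to0$. Let $W_\ell(g)$ be the weight of the finite fillings of a face with $\ell$ closed legs. Contracting the outermost clusters, as seen from the boundary, gives
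\begin{equation}\label{fixed}
W_\ell(g)=W_\ell[q(g)],\qquad q_k(g)=g1_{k=3}+F_k(g,W(g)).
\end{equation}
Here $F_k$ is a sum over non-trivial clusters rooted at a leg, with $k$ legs in the root face. The summand is $g^{|K|}w(K)\prod W_{\ell_i}$, the product being over the other faces.

Let $g_0$ be the critical value for $\beta=0$, so that $g_c\in[g_0/2,g_0]$. We only consider $g\in[g_0/4,2g_0]$. Put $A=4/g_0$. By (B1), $c_+\le A$ whenever $q(g)$ is admissible. There are at most $C^n$ clusters of size $n$, and each has at most $3n$ legs. Hence there is $\theta_1$, tending to $0$ with $\beta$, with the following property in the region $\{W_\ell\le A^\ell\ \forall\ell\}$. We have $F_k\le\theta_1^k$, and increasing $g$ by at most $x$ and each $W_\ell$ by at most $xA^\ell$ increases $F_k$ by at most $x\theta_1^k$.

By monotone convergence $q(g_c)$ is admissible. For $g<g_c$ the sum $Y=\sum_kq_k'(g)A^k$ is finite by convexity. By (B3),
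\begin{equation}\label{deriv}
W_\ell'(g)\le Yc_+^\ell,\qquad q_k'(g)\le1_{k=3}+(1+Y)\theta_1^k .
\end{equation}
Therefore $Y\le C$ for all $g\le g_c$.

We claim that $q(g_c)$ is critical. If not, (B4) shows that $q^*_k=q_k(g_c)+x(2A)^{-k}$ is admissible for small $x$, and (B3) gives $W_\ell[q^*]\le W_\ell(g_c)+xA^\ell$. For $g=g_c+\frac x2(2A)^{-3}$ we obtain $g1_{k=3}+F_k(g,W[q^*])\le q_k^*$. Induction on the nesting depth of clusters yields $q(g)\le q^*$. The partition function is then finite at $g>g_c$, a contradiction.

\step{Step 2: the local limit.}
By (B4), the normalizing constant $\mathcal Z(g)$ of \eqref{model} diverges as $g\uparrow g_c$. Let $P$ be a connected union of whole clusters and closed edges which contains the root. Let $\ell_1,\dots,\ell_s$ be the numbers of legs in its faces. Its probability is $\mathcal Z^{-1}(g\partial_g)^2[g^{|P|}w(P)\prod W_{\ell_i}]$. Taking $P$ to consist of bare vertices shows that $\mathcal Z^{-1}(g\partial_g)^2W_\ell\le CA^\ell$. Pass to a subsequence along which these ratios converge to numbers $C_\ell$. By \eqref{deriv}, the probability of $P$ tends to
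\begin{equation}\label{limit}
g_c^{|P|}w(P)\sum_iC_{\ell_i}\prod_{j\ne i}W_{\ell_j}(g_c).
\end{equation}
Degrees are bounded and the clusters are uniformly subcritical, so \eqref{limit} defines a subsequential local limit. It is infinite and unimodular. Summing over fillings shows that the $i$th term is the probability that $P$ occurs and all faces but the $i$th are finite. So the limit is one-ended.

By \eqref{deriv} and \eqref{limit}, the root cluster encloses finitely many vertices on average. By mass transport, each vertex is enclosed by finitely many clusters. Now fix a coarse piece with prescribed contents. It occurs exactly when the underlying cubic piece occurs with closed legs and is not enclosed by an outside cluster. The conditional probability of the last event depends only on the perimeter. This gives the independence in (a), and shows that the coarse map is Markovian with weights $q(g_c)$. Lemma~\ref{lem-crit} identifies it. A unimodular law is recovered from $\PP^*$ by mass transport, so the limit does not depend on the subsequence. Finally, the probability in (b) is at least $1-\sum_kk\,\theta_1^kA^k$.

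\step{Step 3: hull volumes.}
Let $(\psi_j)$ and $(\chi_i)$ be the laws of the strict descending and weak ascending ladder heights. By (B1), $|\psi_j-\psi_{j+1}|\le Cj^{-5/2}$. Also $\chi_i\le\nu([i,\infty))$. The Wiener--Hopf factorization gives
\[
\nu(-j)=\textstyle\sum_i\chi_i(\psi_j-\psi_{j+i})\le Cj^{-5/2}.
\]
The measure $\nu$ is centered, and $|\fh(\ell+k)/\fh(\ell)-1|\le C|k|/\ell$. Hence a peeling step from perimeter $\ell$ changes the squared perimeter by $\sum_k\nu(k)\frac{\fh(\ell+k)}{\fh(\ell)}(2\ell k+k^2)\le C\sqrt\ell$ on average. The positive part of the change in perimeter has mean at most $C$. By \eqref{deriv}, the step adds on average at most $C\ell$ vertices of $\cM_\beta$.

Peel the coarse map by layers, and let $y_R$ be the mean squared perimeter after $R$ rounds. A round which starts at perimeter $\ell$ has at most $\ell$ steps. So $y_{R+1}\le y_R+Cy_R^{3/4}$, and thus $y_R\le CR^4$. Round $R+1$ adds on average at most $Cy_R$ vertices. The first $R+1$ rounds cover $\overline B_R$, which proves (c).
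\end{proof}

\section{A common coarse map}\label{sec-coupling}

We start from the open edges of Proposition~\ref{prop-inf} and open more of them. We work under $\PP^*$, for which mass transport holds between the initially coarse half-edges. The construction is applied both to $\cM_\beta$ and to $\cM_0$.

\subsection{Marks}

Fix $N\ge11$ and put $\alpha=300N$. Let $c_0\in(0,1)$ be the universal constant of Lemma~\ref{lem-density} below, and put $b=c_0^2/100$. Define
\begin{gather*}
\bar z_j=\delta j^{-\alpha},\qquad T_j=Dj^{100}\qquad(j\ge4),\\
\bar z_1=b\bar z_5,\qquad\bar z_2=b\bar z_1,\qquad T_1=1,\qquad T_2=2 .
\end{gather*}
We choose the integer $D$ large, then $\delta$ small, and then $|\beta|$ small. In this section $C$ may depend on $R_0$, $N$ and $D$, but not on $\delta$ or $\beta$.

Let $z_j\in[0,\bar z_j]$ for $j\ne3$. On each initially coarse half-edge, place a Poisson number of \emph{marks of type $j$}, with mean $z_j$. Each mark carries a uniform label in $[0,1]$ and a simple random walk path of $T_j$ steps on the cubic map, whose first step follows that half-edge.

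The marks are executed in order of type, and by label within a type. A mark whose half-edge is no longer coarse does nothing. Any other mark follows its path and opens the edges it crosses. A mark of type $j\ge4$ stops as soon as its coarse vertex has degree at least $j$. If its path ends first, we say that it \emph{fails}.

Define \emph{dominating clusters} by opening all edges of all paths, in addition to the initially open edges. Let $\mathcal D(v)$ be the one containing $v$.

\begin{lem}\label{lem-dom}
For every vertex $v$ and every $s\ge1$,
\begin{equation}\label{tail}
\PP^*[\,|\mathcal D(v)|>s\mid\cM_\beta]\le s^{-N}.
\end{equation}
If only marks of type at most $k^{1/800}$ are used and $k>3$, then $\PP^*[|\mathcal D(v)|\ge k/3\mid\cM_\beta]\le C\delta k^{-\alpha-1}$. The mean number of marks whose dominating cluster contains or encloses the root is at most $C\delta$.
\end{lem}
\begin{proof}
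Given the map, the event that the root is coarse is decreasing in the active set. By the Harris inequality we may drop this conditioning, and we may also place marks on all half-edges. Counting measure is stationary for the walk. So the mean number of paths of type $j$ through a given vertex is at most $3z_j(T_j+1)$, whatever the map.

Explore $\mathcal D(v)$ one vertex at a time. Its size is dominated by that of a branching process with compound Poisson offspring $\xi$. The jumps of $\xi$ have size $T_j$ at rate $3z_j(T_j+1)$, and the active vertices add bounded jumps at rate at most $\delta$. For small $\delta$ we have $\EE\xi\le1/2$. The Marcinkiewicz--Zygmund inequality then gives, for $n\ge2$ and integer $s$,
\[
\PP^*[|\mathcal D(v)|>s\mid\cM_\beta]\le\PP[\xi_1+\dots+\xi_s\ge s]\le C_n\EE[\xi^n]s^{-n/2}.
\]
Since $\sum_j\bar z_jT_j^{2N+1}\le C\delta$, the choice $n=2N$ gives \eqref{tail}. With types at most $J$ we have $\EE\xi^n\le C\delta J^{200n}$, and $n=4\alpha+4$ gives the second claim.

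If a mark of type $j$ is added at the root, its dominating cluster has more than $s$ vertices with conditional probability at most $(T_j+1)^{N+1}s^{-N}$. By Proposition~\ref{prop-inf}(c) and a sum over dyadic $s$, it contains or encloses at most $CT_j^{N+1}$ vertices on average. The last claim follows by the Mecke formula and mass transport.
\end{proof}

In particular the execution is well defined. Each vertex is enclosed by finitely many dominating clusters, and each of these carries finitely many marks. We treat them from the outside in. What happens in one of them depends only on it, on those which enclose it, on their marks, and on which of their faces are infinite.

\begin{lem}\label{lem-markov}
At each fixed stage of the execution, the root is coarse and its content is a bare vertex with probability at least $1-C\delta$. Given that the root is coarse, conclusion (a) of Proposition~\ref{prop-inf} holds.
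\end{lem}
\begin{proof}
The first claim follows from Lemma~\ref{lem-dom} and Proposition~\ref{prop-inf}(b). For the second, fix a coarse piece $P$ of perimeter $\ell$ with prescribed contents. Each content is a union of initial contents. The piece occurs if and only if the following three events occur.
\begin{itemize}
\item The underlying piece of the initial coarse map occurs, with its contents.
\item In each prescribed content, the marks executed in isolation produce that content and open none of its legs.
\item The marks outside, executed in isolation, neither open a leg of $P$ nor enclose $P$.
\end{itemize}
Indeed, these regions evolve separately until an edge between them is opened or $P$ is enclosed. The probability of the first event is a product over the contents, times a function of $\ell$. Given it, the other events are independent, and the probability of the last depends only on $\ell$. So the coarse map is Markovian with independent contents.

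By \eqref{tail} and Proposition~\ref{prop-inf}(c), with probability tending to $1$ all clusters within distance $2R^2$ of the root have at most $R$ vertices. So coarse balls grow polynomially, and Lemma~\ref{lem-crit} applies.
\end{proof}

Consequently, a mark added at a coarse root performs a peeling exploration of an infinite Boltzmann map to which Lemma~\ref{lem-peel} applies. A peeling step occurs each time its path crosses a coarse edge.

\subsection{Estimates for the degree distribution}

Let $n_k$ be $1/k$ times the probability that the root is coarse and its coarse vertex has degree $k$. This is the density of coarse vertices of degree $k$. By Lemma~\ref{lem-markov},
\begin{equation}\label{pn}
kn_k\le p_k\le2kn_k .
\end{equation}

\begin{lem}\label{lem-density}
There is a universal $c_0>0$ such that, after all marks have been executed,
\[
c_0z_k-b\bar z_k\le n_k\le z_k+5b\bar z_k\qquad\text{for all }k\ne3 .
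\]
\end{lem}
\begin{proof}
By mass transport, the change in $n_k$ is the mean number of vertices of degree $k$ created by the marks at the root, minus the mean number that they destroy. By the Mecke formula, both are computed by adding one mark at the root.

\step{Step 1: failures.}
Consider a mark of type $j\ge4$, and let $n=\lceil T_j^{1/23}\rceil$. In this step the constants are universal. By Lemma~\ref{lem-peel}(c), the mark makes at most $n$ peeling steps, except with probability $Cj^2/n$. By \eqref{tail} and Proposition~\ref{prop-inf}(c), except with probability $C/n$, the hull $\overline B_{4n^2}$ has at most $n^{11}$ vertices and meets no earlier cluster with more than $n$ vertices. On these events the mark stays in that hull.

Random walk leaves a set of $V$ vertices in mean time at most $3V^2$. So the probability of failure is at most $C(j^2/n+n^{22}/T_j)\le CD^{-1/23}j^{-2}$. Choose $D$ so that this is at most $b^35^{-\alpha}j^{-2}$.

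\step{Step 2: upper bound.}
Fix $J$. Let $Y$ be the supremum of $n_k/\bar z_k$ over $k\neq 3$ and over all stages up to type $J$. It is finite by the second claim of Lemma~\ref{lem-dom}. That claim also gives $k_0$, independent of $\delta$, such that for $k>k_0$ we have $n_k\le b\bar z_k$ as long as only types at most $k^{1/800}$ have been executed. We take $k_0\ge4^{800}$. For $k\le k_0$ we have $n_k\le b\bar z_k$ initially, if $|\beta|$ is small. The subsequent gains in $n_k$ are as follows.
\begin{itemize}
\item Marks of type $k$ contribute at most $z_k$.
\item Marks of type $j>k$ with $j\ge4$ contribute only if they fail. The total is at most $b\bar z_k$.
\item Marks of types $1$ and $2$ matter only for $k\le k_0$. If they meet only coarse vertices of degree $3$, then type $1$ produces degree $1$ or $4$, and type $2$ produces degree at most $5$. Those of type other than $k$ thus contribute at most $2b\bar z_k$. They meet another degree with probability at most $C\delta$, which contributes at most $C\delta\bar z_k$.
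\item Marks of type $4\le j<k$ contribute only by overshooting. By Lemma~\ref{lem-peel}(c) and \eqref{pn}, type $j$ contributes at most
\[
CY\delta\,\bar z_j\sum_{d<j}d\,(k-j+d+2)^{1-\alpha}.
\]
For $j\ge k/2$ this is at most $CY\delta\bar z_k(k-j)^{3-\alpha}$. For $j<k/2$ it is at most $CY\delta\bar z_k\,kj^{2-\alpha}$, and we only need these terms if $k\le k_0$ or $j>k^{1/800}$. The sum over $j$ is at most $CY\delta\bar z_k$.
\end{itemize}
Hence $n_k\le z_k+(4b+C\delta(1+Y))\bar z_k$. For small $\delta$ this gives $Y\le2$ for every $J$, and then the upper bound at all stages.

\step{Step 3: lower bound.}
A mark of type $k\ge4$ at a coarse root overshoots with probability at most $C\sum_{i\ge4}i^2p_i\le C\delta$. So it creates a vertex of degree $k$ with probability at least $1/2$. A mark of type $1$ does so if it starts at a vertex of degree $3$ and glues two adjacent legs. A mark of type $2$ does so if it first absorbs a bare vertex and then glues two adjacent legs. Both have probability bounded below, since $\nu(-2)\ge c$. The density created is thus at least $c_0z_k$, with $c_0$ universal.

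These vertices can only be destroyed by marks of type $j\ge k$. By Lemma~\ref{lem-peel}(b) and (c), such a mark destroys on average at most $Cj^3p_k\le Cj^4\bar z_k$ vertices of degree $k$. The total loss is at most $C\bar z_k\sum_j\bar z_jj^4\le C\delta\bar z_k\le b\bar z_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-coupling}}

On $\cM_\beta$ use the intensities $\frac{c_0}8\bar z_k$, and let $p^\beta$ be the final degree law. On $\cM_0$ use intensities $z$ in the compact convex set $\prod_{k\ne3}[0,\bar z_k]$, and let $p(z)$ be the final degree law. Each $p_k(z)$ is continuous in $z$. Indeed, the proof of Lemma~\ref{lem-dom} bounds the probability that a change from $z$ to $z'$ affects the root by $C\sum_j|z_j-z_j'|T_j^{N+1}$.

By Lemma~\ref{lem-density}, \eqref{pn} and the choice of $b$,
\[
z_k=0\ \Longrightarrow\ p_k(z)<p_k^\beta,\qquad z_k=\bar z_k\ \Longrightarrow\ p_k(z)>p_k^\beta ,
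\]
whatever the other coordinates are. Consider the map whose $k$th coordinate is the point of $[0,\bar z_k]$ closest to $z_k+p_k^\beta-p_k(z)$. It has a fixed point by the Schauder--Tychonoff theorem. At this point $p_k(z)=p_k^\beta$ for all $k\ne3$, and hence also for $k=3$. By Lemma~\ref{lem-peel}(a), the two coarse maps have the same law.

Now refill the coarse map of $\cM_0$ using the content laws of $\cM_\beta$. The resulting map and $\cM_\beta$ are both obtained from the same refilled Boltzmann map by biasing with a positive density and moving the root. So they have the same null events among those which do not depend on the root. Such events are trivial for the new map, since it is an equivariant function of the ergodic map $\cM_0$ with i.i.d.\ labels. The two laws therefore agree on these events. By the shift-coupling theorem \cite{Khe18}, the new map can be re-rooted so as to have the law of $\cM_\beta$. This proves (i).

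For (ii), Lemma~\ref{lem-density} gives $p_k^\beta\ge c\delta k^{-\alpha}$. By \eqref{tail}, the new skeleton of a vertex of degree $k$ has more than $s$ vertices with probability at most $C\delta^{-1}(k^{300}/s)^N$. If the old skeleton contains $v$, then $k\le3|\mathcal D(v)|$. So (ii) follows from \eqref{tail} once $N>300m$. \qed

\section{Comparison with SLE cells}\label{sec-compare}

We will tile $\CC$ by segments $H_y$ of $\eta$ with mass in $[\ep,2\ep)$, called \emph{cells}. Let $d_y$ and $|H_y|$ be their diameters and areas. Two cells are \emph{adjacent} if they contain times at $d_L$- or $d_R$-distance zero. The cells meeting a connected compact set are connected under adjacency.

Given positions $\phi(v)\in\CC$ for the vertices of $\cM_\beta$, let $|f|$ be the Euclidean length of an edge $f$. Put
\[
\cE(u;U)=\tfrac12\sum_{v:\,\phi(v)\in U}\ \sum_{v'\sim v}(u(v)-u(v'))^2,\qquad\cE(u)=\cE(u;\CC),
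\]
with neighbors counted with multiplicity. We write $U^+$ for an $o(1)$-neighborhood of $U$.

\begin{prop}\label{prop-compare}
If $|\beta|$ is small, there are couplings of $\cM_\beta$ with $(h,\eta)$, positions $\phi$, and for each cell a vertex $\iota(y)$, a finite subgraph $G_y$ of $\cM_\beta$ and a number $\Lambda_y\ge1$, with the following properties. Write $\osc_yu$ for the oscillation of $u$ on $G_y$. For each compact $\cK$, with probability tending to $1$ as $\ep\to0$:
\begin{enumerate}[(a)]
\item If $H_y$ meets $\cK$, then $G_y$ contains $\iota(y)$ and $\iota(y')$ for all adjacent $y'$. Uniformly over such $y$, both $\Lambda_y^2d_y$ and $\operatorname{diam}(H_y\cup\phi(G_y))$ are $o(1)$.
\item For all $U\subset\cK$ and all $u$, we have $\sum_{y:H_y\cap U\ne\emptyset}(\osc_yu)^2/\Lambda_y\le\cE(u;U^+)$.
\item Let $f$ have an endpoint in $\phi^{-1}(\cK)$ and $|f|>0$. The cells with $f\in G_y$ cover a connected set joining the positions of its endpoints, and $|f|^2\le\sum_{y:f\in G_y}\Lambda_yd_y^2/\#G_y$, where $\#$ counts edges.
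\end{enumerate}
Moreover, if $0\notin\cK$, then the $L^{100}(\cK)$-norms of the functions
\[
w_\ep=\sum_y\frac{\Lambda_yd_y^2}{|H_y|}\,1_{H_y}
\]
are tight as $\ep\to0$.
\end{prop}

We fix a small $\zeta>0$. In expressions such as $k^{C\zeta}$, the constant $C$ is universal.

\subsection{Construction of the embedding}

\paragraph{The uniform map.} The loopless UIPT is built from a bi-infinite word of i.i.d.\ uniform letters $a,b,c$ \cite{BHS23}. At each stage, the boundary of the part already built consists of a \emph{top} side and of a left and a right stack of sides. Each stack is a path starting at an endpoint of the top. The letter $a$ (resp.\ $b$) glues a new triangle to the top. One of its free sides is pushed on the left (resp.\ right) stack, and the other becomes the top. The letter $c$ pops one side from each stack, glues the older one to the top, and makes the other the top.

Let $\cT$ be the dual cubic map, whose vertices are the triangles. Up to the choice of root, $\cM_0$ is obtained from $\cT$ by the standard core decomposition (see \cite[Section 7]{AS03}). Independently, each edge $e$ is subdivided into a path $\pi_e$ of geometric length, and a finite Boltzmann cubic map is attached to each new vertex by a bridge. The inserted volume has finite mean. We project all vertices inserted in $e$ to one endpoint of $e$.

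We then apply Theorem~\ref{thm-coupling} to obtain $\cM_\beta$. Each coarse vertex is \emph{anchored} at the projection of a uniform vertex of its old skeleton. It is \emph{represented} by a uniform vertex of its new skeleton. All the randomness used here is attached independently to the letters.

\paragraph{Coupling with $Z$.} Measure time in units of $\ep$. After rescaling, $Z=(B^a-B^c,B^b-B^c)$ for independent standard Brownian motions $B^a,B^b,B^c$ whose sum is independent of $(h,\eta)$. Take an independent Poisson process of rate $\ep^{1-\zeta}$, and delete each point which has another within distance $1$ to its left. The remaining points cut $\mathbb R$ into \emph{blocks}. Halve each block repeatedly until the lengths lie in $[1,2)$. We call all these intervals \emph{dyadic}, and the smallest ones \emph{leaves}. The cell $H_y$ is the image under $\eta$ of the leaf $y$, and $t_y$ is the midpoint of $y$.

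For each $B\in\{B^a,B^b,B^c\}$, build a rate one Poisson process $\Pi$ by the dyadic scheme of \cite{KMT75}. The count $\Pi(I)$ of a block is the quantile transform of the increment $B(I)$. If $I$ has halves $I',I''$, then $\Pi(I')$ is the $\mathrm{Bin}(\Pi(I),\frac12)$ quantile transform of $\xi=(B(I')-B(I''))/\sqrt{|I|}$. Within leaves, points are placed uniformly. The three processes give the times of the letters $a,b,c$. Let $S=(S^L,S^R)$ be the stack heights.

Put $e(I)=\Pi(I)-|I|-B(I)$. The Poisson quantile inequality gives $|e(I)|\le C(1+B(I)^2/|I|)$ for blocks. Tusn\'ady's inequality \cite{BM89} gives $|\Pi(I')-\frac12\Pi(I)-\frac12\sqrt{\Pi(I)}\,\xi|\le1+\xi^2/8$. Since $|\sqrt{\Pi(I)}-\sqrt{|I|}|\le\sqrt{|e(I)|}+|B(I)|/\sqrt{|I|}$, we get
\begin{equation}\label{kmt}
|e(I')|\vee|e(I'')|\le\tfrac34|e(I)|+C\big(1+\xi^2+B(I)^2/|I|\big).
\end{equation}

\paragraph{Positions.} A triangle is placed at the value of $\eta$ at its creation time. For a vertex $v$ of $\cM_\beta$, let $\phi(v)$ be the position of the anchor of its coarse vertex. Let $\tau(t)$ be the triangle carrying the top at time $t$, and let $v^L(t),v^R(t)$ be the endpoints of the top. Let $\iota(y)$ be the representative of the coarse vertex whose old content contains $\tau(t_y)$.

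\subsection{Regularity around a fixed point}

The time $t_z$ is exceptional for $Z$. The next lemma reduces estimates near $t_z$, at arbitrarily small scales, to estimates at one scale. Its masses and times are in the original units. Let $\mathsf D(z,\delta)$ be the pair $\big(\eta(t_z+\delta\,\cdot),\ \delta^{-1/2}(Z_{t_z+\delta\cdot}-Z_{t_z})\big)$ on $[-1,1]$, with the curve taken modulo translation and dilation.

\begin{lem}\label{lem-scale}
There is a universal $c>0$ with the following property. For each compact $\cK\subset\DD\setminus\{0\}$ there is $C$ such that, for all $z\in\cK$, $0<m\le\delta\le1$ and measurable $E$,
\[
\PP[\mathsf D(z,m\delta)\in E]\le C\big(\delta+\PP[\mathsf D(z_0,\delta)\in E]\big)^c .
\]
\end{lem}
\begin{proof}
Let $\hat h$ be a whole-plane GFF with average zero on $\partial\DD$. Let $\hat p(\delta)$ be the probability, with $\hat h$ in place of $h$, that $\mathsf D(0,\delta)\in E$ or that its curve leaves $B_{1/2}$. Put $Q=2/\gamma+\gamma/2$. For $m\le1$, decrease $r$ from $1$ until $\hat h_r(0)+Q\log r=\gamma^{-1}\log m$. By the strong Markov property, $\hat h(r\cdot)+Q\log r-\gamma^{-1}\log m$ has the law of $\hat h$ on $\DD$. Hence $\hat p(m\delta)\le\hat p(\delta)$.

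On $\DD$ we have $h=\hat h-\gamma\log|\cdot|$. Near $z$ the logarithm is removed by a change of measure with an $L^2$ density. On a small fixed disk around $z$, what remains is a rescaled copy of $\hat h|_\DD$ plus an independent Gaussian constant. Condition on this constant. It multiplies $m$ by a log-normal factor, and the product is at most $1$ except with probability $C\delta$. Thus $\PP[\mathsf D(z,m\delta)\in E]\le C(\delta+\hat p(\delta))^{1/2}$.

Finally, $\hat h|_{B_{1/2}}$ and the rescaled restriction of $h$ to $B_{1/8}(z_0)$ have equivalent Gaussian laws. The density therefore lies in $L^{1+c}$. H\"older's inequality and (L1) bound $\hat p(\delta)$ as required.
\end{proof}

We return to time units of $\ep$. Let $J_\infty$ be the union of the blocks meeting $[-\ep^{-1-\zeta},\ep^{-1-\zeta}]$. Let $J$ be dyadic or equal to $J_\infty$, and let $k=|J|$. Call $J$ \emph{tame} if:
\begin{enumerate}[({T}1)]
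\item $|B_s-B_t|\le k^\zeta(1+|s-t|)^{1/2}$ on $J$, for all three Brownian motions.
\item For $X\in\{L,R\}$, $u\in J$ and $\ell\ge k^{2\zeta}$, at most $\ell^3$ leaves of $J$ come within $d_X$-distance $\ell$ of $u$.
\item The letters in $J$ alone do not force a triangle created in $J$ to have a vertex of degree more than $k^{3\zeta}$.
\end{enumerate}
Call a leaf $y\subset J$ \emph{deep in $J$} if $d_y^2\le k^\zeta|H_y|$, and if every sequence of at most $k^{1/20}$ cells, starting at $H_y$ and each meeting the previous one, consists of cells of $J$.

Fix a large $k_1=k_1(\zeta)$. The \emph{chain} of $y$ consists of the dyadic intervals containing $y$ with length in $[k_1,\ep^{-1/2}]$, in increasing order, followed by $J_\infty$. If the block of $y$ is shorter than $\ep^{-1/2}$, the chain is just $J_\infty$. Let $J_y$ be the first member such that it and all later members are tame and have $y$ deep in them. Put $k_y=|J_y|$.

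Let $E_\ep$ be the event that $J_\infty$ is tame, has length at most $\ep^{-4/3}$ and at most $\ep^{-3\zeta}$ blocks, and that all cells meeting $\cK$ are deep in $J_\infty$. On $E_\ep$, the length of each member of a chain is at most the cube of that of the previous one.

Suppose that (T1) holds for a member $J$ and for all later members. Iterate \eqref{kmt}, and split any subinterval of $J$ into dyadic intervals and two parts of leaves. This gives
\begin{equation}\label{error}
\sup_{I\subset J}|e(I)|\le k^{C\zeta},\qquad\text{and so}\qquad|d_{S^X}-d_X|\le k^{C\zeta}\ \text{on }J\times J .
\end{equation}
In particular each leaf of $J$ contains at most $k^{C\zeta}$ letters.

\begin{lem}\label{lem-reg}
For each compact $\cK$ we have $\PP[E_\ep]\to1$. There is a universal $c>0$ such that, if $\cK\subset\DD\setminus\{0\}$ and $y$ is the cell containing $z\in\cK$, then
\[
\PP[E_\ep,\ k_y>k]\le C(\cK,\zeta)\,k^{-c}.
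\]
\end{lem}
\begin{proof}
\textit{Step 1: a fixed interval.}
On a fixed interval of length $k$, each of (T1)--(T3) fails with probability stretched exponentially small in $k$. For (T1) this is a Gaussian bound. For (T2), $d_X(u,\cdot)$ is a two-sided Bessel process of dimension $3$, by Pitman's theorem. Its occupation time of $[0,\ell]$, divided by $\ell^2$, has an exponential tail, and (T1) lets us pass from times to leaves. For (T3), degrees in the UIPT have exponential tails \cite{AS03}, which gives the bound $C\exp(-ck^{3\zeta})$. With (L1) and (L4), this shows that $\PP[E_\ep]\to1$.

The word in a dyadic interval $J$ depends on the outside only through the three counts $\Pi(J)$. Let $F$ be the event that (T1) or (T2) fails, or that (T3) fails for \emph{some} choice of counts within $2k^{1/2+\zeta}$ of $k$. For fixed counts, the scheme produces Poisson processes conditioned on these counts. There are polynomially many choices, and each has probability at least $\exp(-Ck^{2\zeta})$. So $F$ also has stretched exponentially small probability. It depends only on the Brownian increments and the uniform variables in $J$.

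\step{Step 2: an interval around $t_z$.}
Except with probability $O(\ep^{1/4})$, the block containing $t_z$ is longer than $\ep^{-1/2}$. Condition on its length, and consider the member $J$ of the chain with a given length $k\le\ep^{-1/2}$. The position of $t_z$ in $J$ is uniform and independent of $(h,\eta)$. Thus
\[
\PP[F\mid h,\eta]=\frac1k\int_0^k\varphi(Z_{t_z-u+\cdot}-Z_{t_z-u})\,du ,
\]
where $\varphi\ge0$ has stretched exponentially small mean under Wiener measure.

Apply Lemma~\ref{lem-scale} with $m\delta=2k\ep$ and $\delta=k^{-\kappa}$, for a small universal $\kappa>0$. At the point $z_0$, one time unit now has mass $k^{-1-\kappa}/2$. The following hold there with polynomially high probability as $k\to\infty$, with an exponent independent of $\zeta$.
\begin{itemize}
\item The displayed average is at most $1/k$. Indeed, by (L3) we may bound the integral by one over the fixed range $[-k^3,k^3]$, and then use Markov's inequality.
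\item Cells near $z_0$ have diameter at most $k^{-1/7}$ and satisfy $d_y^2\le k^\zeta|H_y|$, by (L1).
\item The disk of radius $k^{-1/14}$ around $z_0$ is covered within $k^{1-\kappa}$ time units of $t_{z_0}$, by (L3).
\end{itemize}
The last two imply that sequences of $k^{1/20}$ cells starting at $z_0$ stay in the interior of the segment traced within $k^{1-\kappa}$ units of $t_{z_0}$. This property, the bound on $d_y^2/|H_y|$ and the first item are events for $\mathsf D$. So they transfer to $z$. Also, $t_z$ is within $2k^{1-\kappa}$ of an endpoint of $J$ with probability $O(k^{-\kappa})$. Hence, except with probability $Ck^{-c}$, the leaf $y$ is deep in $J$ and $F$ does not occur.

Sum this bound over the longer dyadic members of the chain. If $F$ occurs for none of them, then \eqref{error} puts the true counts in the allowed range, so (T3) holds as well. Since $k_y\le\ep^{-4/3}$ on $E_\ep$, the range $k>\ep^{-1/2}$ follows after decreasing $c$.
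\end{proof}

\subsection{Proof of Proposition~\ref{prop-compare}}

We work on $E_\ep$ for a compact neighborhood of $\cK$.

\step{Step 1: moves.}
A \emph{move} goes from a time $u$ to a time $u'$ with $d_{S^X}(u,u')\le1$ for some $X\in\{L,R\}$. The following facts are immediate from the rules for the letters. Each time $u$ is within two moves of the creation time of $\tau(u)$. Each triangle carries the top after at most three letters. The creation times of adjacent triangles are joined by at most three moves, each having an end $u$ at which $\tau(u)$ is one of the two triangles. If $d_{S^X}(u,u')\le1$, then $v^X(u)$ and $v^X(u')$ are equal or adjacent.

Let $P_X(s,t)$ be the set of leaves containing a time of $[s,t]$ on the $d_X$-geodesic from $s$ to $t$. Their cells cover a curve from $\eta(s)$ to $\eta(t)$.

Let $J\supset J_y$ be a member of the chain of $y$, and let $k=|J|$. We claim that
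\begin{equation}\label{moves}
\text{every sequence of at most $k^{1/30}$ moves from $t_y$ stays in $J$.}
\end{equation}
A move within $J$ has $|P_X(u,u')|\le k^{C\zeta}$, by \eqref{error} and (T2). Suppose that a move from $u$ leaves $J$, say to the right. Then the minimizer of $X$ on $[u,\sup J]$ is within $d_X$-distance $k^{C\zeta}$ of $u$, and at distance zero from a leaf outside $J$. An exit would thus give a sequence of $k^{1/30+C\zeta}$ cells contradicting deepness. This proves \eqref{moves}.

By \eqref{moves} and (T3), each vertex of the triangulation met within $k^{C\zeta}$ moves of $t_y$ has degree at most $k^{3\zeta}$. Moreover, all times at which the top lies on a triangle at such a vertex are within $k^{C\zeta}$ moves of $t_y$.

\step{Step 2: comparison with $\cT$.}
A \emph{link} is a triple $(s,t,X)$ with $s,t\in J_\infty$, such that either $d_{S^X}(s,t)\le1$, or $s,t$ are the midpoints of two leaves at $d_X$-distance zero. It \emph{passes through} the leaves of $P_X(s,t)$. Let $D_y$ be the largest $d_{S^X}$-distance from $t_y$ to an end of a link through $y$. Let $G_y^\cT$ be the set of edges of $\cT$ incident to a triangle containing $v^X(u)$, for some $X$ and some $u$ with $d_{S^X}(t_y,u)\le D_y$. This set is connected.

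We claim that
\begin{equation}\label{congestion}
D_y,\qquad\#G_y^\cT,\qquad\#\{y':G^\cT_{y'}\cap G_y^\cT\ne\emptyset\},\qquad|P_X(s,t)|\ \text{ for links through }y
\end{equation}
are all at most $k_y^{C\zeta}$. Take a link through $y$. Let $J\supset J_y$ be the first member of the chain which contains both its ends. By \eqref{error} and (T1), both ends are within $|J|^{C\zeta}$ moves of $t_y$. If $J\ne J_y$, then \eqref{moves} puts them in the previous member, whose length is at least $|J|^{1/3}$. This is a contradiction. So $J=J_y$, and (T2) and Step 1 bound the first, second and fourth quantities.

Now let $G^\cT_{y'}$ meet $G_y^\cT$. Take the link which defines $D_{y'}$, and again let $J\supset J_y$ be the first member of the chain of $y$ containing its ends. Then $D_{y'}\le|J|^{C\zeta}$, so these ends are again within $|J|^{C\zeta}$ moves of $t_y$. As before $J=J_y$. Hence $t_{y'}$ lies in one of $k_y^{C\zeta}$ balls of $d_X$-radius $k_y^{C\zeta}$, and (T2) bounds the third quantity.

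For an edge $e$ of $\cT$, Step 1 gives at most three links joining the creation times of its endpoints. We have $e\in G_y^\cT$ for every leaf $y$ they pass through. By the Cauchy--Schwarz inequality,
\begin{equation}\label{lenT}
|e|^2\le\sum_{y:\,e\in G_y^\cT}k_y^{C\zeta}d_y^2 .
\end{equation}

\step{Step 3: comparison with $\cM_\beta$.}
For an edge $e$ of $\cT$, consider the coarse vertices whose old skeletons meet $\pi_e$. Let $\Sigma_e\subset\cM_\beta$ be the union of their new skeletons and their legs. If there are none, then $\pi_e$ lies inside one content, and we let $\Sigma_e$ be its representative. In both cases $\Sigma_e$ is connected, and it contains the representatives corresponding to both endpoints of $e$.

Let $S_e$ be the number of half-edges in these new skeletons and in the dominating clusters meeting $\pi_e$. By Theorem~\ref{thm-coupling}(ii) and \eqref{tail}, $S_e$ has a bounded $m$th moment, conditionally on $(h,\eta)$, the blocks and the word. Here $m$ is as large as we like. Put
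\[
G_y=\bigcup_{e\in G_y^\cT}\Sigma_e,\qquad\Lambda_y=\Big(k_y^\zeta\max_{e\in G_y^\cT}S_e\Big)^C ,
\]
with $C$ a large universal constant.

Each edge $f$ of $\cM_\beta$ satisfies $\sum_{e:f\in\Sigma_e}1/S_e\le2$. Also, $(\osc_yu)^2$ is at most $\#G_y$ times the energy of $u$ on $G_y$. With \eqref{congestion} this gives (b).

An edge $f$ with $|f|>0$ is coarse. Join the anchors of its endpoints by a path through the two old skeletons and $f$, and project this path to $\cT$. Each edge $e$ of the projection has $f\in\Sigma_e$. Applying Cauchy--Schwarz separately to the three parts of the path gives $|f|^2\le C\sum_{e:f\in\Sigma_e}S_e|e|^2$. With \eqref{lenT} this gives (c).

By Lemma~\ref{lem-reg}, for $z$ in a compact subset of $\DD\setminus\{0\}$,
\[
\EE[w_\ep(z)^{100};E_\ep]\le C\,\EE[k_y^{C\zeta};E_\ep]\le C(\cK),
\]
provided that $\zeta$ is small and $m$ is large. Both choices are universal. Other compact sets avoiding $0$ are handled by (L4), which changes $\ep$ and the block rate only by constant factors.

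\step{Step 4: the mesh.}
Take $m>3/\zeta$. With probability tending to $1$, we have $S_e\le\ep^{-\zeta}$ for all edges $e$ created in $J_\infty$. By (L1), near $\cK$ we then have $\Lambda_y^2d_y=o(1)$. Likewise the sets $G_y^\cT$ and the projected dominating clusters have Euclidean diameter $o(1)$.

It remains to show that a dominating cluster which encloses a triangle near $\cK$ is within distance $o(1)$ of it. Suppose that the distance is at least $\rho>0$. The sets $G^\cT_y$ are connected and small, so the cluster encloses $\tau(t_y)$ for all cells in a disk of radius $\rho/2$. These are a positive fraction of the triangles created in a time interval of length $O(1/\ep)$. But the maximal filled dominating clusters partition the triangles into finite sets, in a stationary way whose law does not depend on $\ep$. By the ergodic theorem, the event in question has probability tending to $0$. This completes the proof of (a). \qed

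\medskip
The same proof shows that the construction is local.

\begin{lem}\label{lem-local}
Let $Q$ be a square with center $z$, and let $I$ be the maximal time interval around $t_z$ during which $\eta$ stays in $B_r(z)$. Suppose that $\overline Q$ lies in the interior of $\eta(I)$. Then, outside an event of probability $o(1)$ as $\ep\to0$, the vertices in $\phi^{-1}(Q)$, their edges and the positions of their neighbors are given by a function of $\eta|_I$, the increments of $Z$ on $I$, and the auxiliary randomness in $I$. This function commutes with rigid motions.
\end{lem}
\begin{proof}
The blocks near $Q$ have images of diameter $o(1)$, and the word in a block depends only on data in that block. By Step 4, all moves, all dominating clusters meeting or enclosing a vertex near $Q$, and the regions which they enclose, stay within distance $o(1)$. So all of them are seen in the blocks contained in $I$. The infinite face of such a cluster is the one which reaches distant triangles. By the remark after Lemma~\ref{lem-dom}, these data determine the open edges.
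\end{proof}

\section{Identifying the subsequential limit}\label{sec-limit}

Call a sequence of realizations with $\ep\to0$ \emph{regular} if (a)--(c) of Proposition~\ref{prop-compare} eventually hold on each compact set, and $w_\ep$ converges weakly in $L^{100}_{\rm loc}(\CC\setminus\{0\})$ to some $w$. For a function $u$ on $\cM_\beta$, define $\tilde u$ on $\CC$ by $\tilde u=u(\iota(y))$ on $H_y$. Property (c) implies that, for $\varphi\ge0$,
\begin{equation}\label{upper}
\sum_{f}|f|^2\varphi(f)\le\sum_y\Lambda_yd_y^2\max_{f\in G_y}\varphi(f).
\end{equation}
In particular, the edges at vertices of $\phi^{-1}(U)$ satisfy $\sum|f|^2\le\int_{U^+}w_\ep$.

\subsection{Compactness}

Put $q=200/101$, so that the conjugate exponent is $q'=2+2/99$.

\begin{lem}\label{lem-compact}
Along a regular sequence, let $u_\ep$ be locally uniformly bounded, with bounded energy on compact subsets of $\CC\setminus\{0\}$. Then a subsequence of $\tilde u_\ep$ converges in $L^1_{\rm loc}(dz)$ to some $u\in W^{1,q}_{\rm loc}(\CC\setminus\{0\})$. If $h$ is fixed along the sequence, it also converges in $L^1_{\rm loc}(\mu_h)$ to the precise representative of $u$. For each square $Q$ with $0\notin\overline Q$,
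\begin{equation}\label{coercive}
\Big(\int_Q|\nabla u|\Big)^2\le C\liminf_{\ep\to0}\cE(u_\ep;Q)\int_Qw .
\end{equation}
\end{lem}
\begin{proof}
We work on compact sets avoiding $0$. Let $\hat H_y$ be the $d_y$-neighborhood of $H_y$, and put $g=\sum_y(\osc_yu_\ep)\,d_y^{-1}1_{\hat H_y}$. The cells meeting a line segment are connected under adjacency. So, whenever $|z-z'|\ge\max_yd_y$,
\begin{equation}\label{gradient}
|\tilde u_\ep(z)-\tilde u_\ep(z')|\le\int_{[z,z']}g .
\end{equation}
For $\varphi\ge0$ we have $\int_{\hat H_y}\varphi\le Cd_y^2\inf_{H_y}M\varphi$, where $M$ is the maximal function. By Cauchy--Schwarz and (b),
\[
\int g\varphi\le C\Big(\sum_y\frac{(\osc_yu_\ep)^2}{\Lambda_y}\Big)^{1/2}\Big(\int w_\ep(M\varphi)^2\Big)^{1/2}.
\]
The last factor is at most $C\|w_\ep\|_{100}^{1/2}\|\varphi\|_{q'}$. Hence $g$ is bounded in $L^q$. With \eqref{gradient}, this gives compactness and $u\in W^{1,q}$. The same bound with $\varphi=1$, applied on smaller squares, gives \eqref{coercive}.

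Let $\bar u_\ep^\rho(z)$ be the average of $\tilde u_\ep$ over $B_{2\rho}(z)\setminus B_\rho(z)$. Averaging \eqref{gradient} gives, at \emph{every} point $z$,
\[
|\tilde u_\ep(z)-\bar u^\rho_\ep(z)|\le C\int_{B_{2\rho}(z)}\frac{g(z')}{|z-z'|}\,dz' .
\]
By (L2), $\|r^{-1}1_{B_r}*\mu_h\|_{q'}^{q'}\le Cr^{2-q'+(q'-1)/20}$ locally, and this exponent is positive. Summing over dyadic $r\le2\rho$ gives $\|\tilde u_\ep-\bar u_\ep^\rho\|_{L^1(\mu_h)}\le C\rho^c$. For fixed $\rho$ the averages converge locally uniformly. This proves the convergence in $L^1_{\rm loc}(\mu_h)$.
\end{proof}

\subsection{The limiting Dirichlet energy}

Let $Q$ be a half-open dyadic square with $0\notin\overline Q$, and let $\xi\in\mathbb R^2$. Let $a_\ep(Q,\xi)$ be the minimum of $\cE(u;Q)$ over all $u$ which equal $\xi\cdot\phi$ at the vertices outside $\phi^{-1}(Q)$ and at their neighbors. It is a quadratic form in $\xi$, and it is subadditive under subdivision of $Q$.

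\begin{prop}\label{prop-hom}
Each sequence $\ep\to0$ has a subsequence along which $a_\ep(Q,\xi)\to\sigma|\xi|^2|Q|$ in probability for all $Q$ and $\xi$, where $\sigma\in(0,\infty)$ is deterministic. Along any regular sequence with these limits, the following hold.
\begin{enumerate}[(i)]
\item In Lemma~\ref{lem-compact}, $\liminf\cE(u_\ep;U)\ge\sigma\int_U|\nabla u|^2$ for each open set $U$.
\item For each $f\in\mathcal C$ there are $f_\ep$, supported over a fixed compact set, with $\max|f_\ep-f\circ\phi|\to0$ and $\cE(f_\ep)\to\sigma\int|\nabla f|^2$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition~\ref{prop-compare} and the Skorokhod theorem, we may assume that the sequence is almost surely regular and that $a_\ep(Q,\xi)\to a(Q,\xi)$. By \eqref{upper}, $a(Q,\xi)\le|\xi|^2\int_Qw$. Let $Q_j(z)$ be the dyadic square of side $2^{-j}$ containing $z$. The ratios $a(Q_j(z),\xi)/|Q_j(z)|$ form a locally uniformly integrable submartingale under Lebesgue measure. So they converge a.e.\ to $\xi\cdot A(z)\xi$ for a matrix field $A\le w$, and $a(Q,\xi)\le\int_Q\xi\cdot A\xi$. Applying \eqref{coercive} to the minimizers gives $|\xi|^2|Q|^2\le Ca(Q,\xi)\int_Qw$. Hence $A\ge c/w$.

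\step{Step 1: $A$ is a deterministic constant scalar.}
Fix distinct points $z,z'$ with $|z|,|z'|\notin\{0,1\}$. On small disks around them, consider $h$ and the auxiliary field of (L5). Their law is absolutely continuous with respect to a reference law in which the two disks carry independent copies of the auxiliary field and of a massive GFF. The germ $\sigma$-algebra at $\{z,z'\}$ is trivial under the reference law. By backward martingale convergence, the two laws become close in total variation as the radius $r$ of the disks tends to $0$.

Under the reference law the two disks are independent, and the field and curve in each are invariant in law under rigid motions. Apply Lemma~\ref{lem-local} to $Q_j(z)$ and $Q_j(z')$. Send $\ep\to0$, then $j\to\infty$, and then $r\to0$. For a.e.\ pair $(z,z')$, we find that $A(z)$ and $A(z')$ are independent, with a common law which is invariant under rotation by $\pi/2$.

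For bounded continuous $F$ and bounded $U$, the integral $\int_UF(A(z))\,dz$ therefore has variance zero. So $A$ is a.e.\ equal to one deterministic matrix. It is invariant under rotation by $\pi/2$, and so equals $\sigma\,\mathrm{Id}$. The bounds above give $0<\sigma<\infty$.

\step{Step 2: proof of (i).}
Pass to a subsequence along which the measures $\cE(u_\ep;\cdot)$ converge to a measure $\lambda$. Let $z$ be a Lebesgue point of $w$ and $w^{100}$, at which $\lambda$ has a density and $u$ is differentiable in the $L^{200}$ sense. Almost every point qualifies, since $200$ is the Sobolev exponent of $q$. Let $\ell$ be the tangent affine function, and let $Q=Q_j(z)$ have side $r$.

Take a cutoff $\chi$ compactly supported in the interior of $Q$. Let it equal $1$ outside a boundary layer $V$ of width $\theta r$, and let $|\nabla\chi|\le C/(\theta r)$. Use $\ell+\chi(u_\ep-\ell)$, with $\ell$ and $\chi$ evaluated at $\phi$, as a competitor for $a_\ep(Q,\nabla\ell)$. We bound the cutoff term by \eqref{upper}, noting that $\sum_y\Lambda_yd_y^2(\osc_yu_\ep)^2\to0$ by (a) and (b). In the limit,
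\[
a(Q,\nabla\ell)^{1/2}\le\lambda(\overline Q)^{1/2}+|\nabla\ell|\Big(\int_Vw\Big)^{1/2}+\frac C{\theta r}\Big(\int_Qw\,|u-\ell|^2\Big)^{1/2}.
\]
The last integral is $o(r^4)$ by H\"older's inequality. Divide by $r$, and send $r\to0$ and then $\theta\to0$. This gives $\sigma|\nabla u(z)|^2\le\frac{d\lambda}{dz}(z)$, which proves (i).

Apply (i) to the minimizers for $a_\ep(Q,\xi)$. It gives $a(Q,\xi)\ge\sigma|\xi|^2|Q|$, and we already have the reverse inequality. The limit is deterministic, so the convergence holds in probability.

\step{Step 3: proof of (ii).}
On each square $Q$ of side $2^{-j}$ on which $f$ is not constant, let $\xi_Q$ be the gradient of $f$ at the center. Add to $f\circ\phi$ the difference between the minimizer for $a_\ep(Q,\xi_Q)$ and $\xi_Q\cdot\phi$. By the maximum principle this changes $f\circ\phi$ by $O(2^{-j})$. By \eqref{upper}, the square root of the resulting energy is at most $(\sum_Qa_\ep(Q,\xi_Q))^{1/2}+O(2^{-j})$. Let $j\to\infty$ slowly, and use (i) for the matching lower bound.
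\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

\textit{Step 1: the measure and the time scale.}
The numbers of vertices of $\cM_\beta$ anchored at successive letters form a stationary ergodic sequence. Their mean is finite by mass transport, since the coarse map has positive density in both $\cM_0$ and $\cM_\beta$. By the ergodic theorem and the continuity of $\eta$, there is $\bar m\in(0,\infty)$ such that the image under $\phi$ of $\mu_\ep=(\ep/\bar m)\sum_v\delta_v$ converges to $\mu_h$. With Proposition~\ref{prop-compare} this proves (i), after $\ep$ is replaced by $\bar m\ep$.

Let $y(v)$ be the leaf containing the creation time of the anchor of $v$. The ergodic theorem also shows that
\begin{equation}\label{near}
\mu_\ep\{v\in\phi^{-1}(B):\operatorname{dist}(v,\iota(y(v)))>K\}\to0\quad\text{as $\ep\to0$ and then $K\to\infty$.}
\end{equation}

Fix a square $Q$ and a unit vector $\xi$, and let $\sigma_\ep$ be a median of $a_\ep(Q,\xi)/|Q|$. By Proposition~\ref{prop-hom}, $\sigma_\ep\asymp1$. The form $\mathcal D_\ep=\cE/(2\sigma_\ep)$ on $L^2(\mu_\ep)$ defines a continuous-time simple random walk $X$ with jump rate $m_\ep=3\bar m/(2\sigma_\ep\ep)$. By the law of large numbers, it suffices to prove (iii) for this walk.

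Realize all the couplings with the same $(h,\eta)$. Suppose that (ii) or (iii) fails with probability bounded below along some sequence. By tightness and Proposition~\ref{prop-hom}, there is then a realization and a regular subsequence along which it fails, and along which the conclusions of that proposition and of this step hold. It therefore suffices to argue deterministically along such a sequence.

\step{Step 2: the Tutte embedding.}
Let $u$ be a limit of $\xi\cdot\psi_\ep$, as in Lemma~\ref{lem-compact}. To bound the energy, take a smooth $f$ which is constant near $0$ and equals $\xi\cdot z$ outside a small disk. Correct it, as in Step 3 above, on the squares inside $B$. This gives a competitor for $\xi\cdot\psi_\ep$. By Proposition~\ref{prop-hom}(i), $\int_B|\nabla u|^2\le\inf_f\int_B|\nabla f|^2=|\xi|^2|B|$. Since $u=\xi\cdot z$ outside $B$, we get $u=\xi\cdot z$ everywhere.

Put $v_\ep=\xi\cdot(\psi_\ep-\phi)$, so that $\tilde v_\ep\to0$ in $L^1_{\rm loc}$. Fix $\rho>0$. Away from $0$, properties (a) and (b) show that the cells with $\osc_yv_\ep>\rho$ have total diameter $o(1)$. By Fubini's theorem, we can choose a grid of lines of mesh at most $\rho$, bounded away from $0$, which avoids these cells, and on which $\int g^q$ is bounded and $\int|\tilde v_\ep|\to0$. By \eqref{gradient}, $\tilde v_\ep\to0$ uniformly on the grid. By (c), we have $|v_\ep|\le2\rho$ at both ends of every edge crossing it. The maximum principle in each grid rectangle gives $|v_\ep|\le C\rho$ everywhere. This proves (ii).

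\step{Step 3: finite-dimensional distributions.}
Let $G^\ep_\lambda$ and $G_\lambda$ be the resolvents of the walk and of LBM. For $f\in C_c(\CC)$, the function $u_\ep=G_\lambda^\ep(f\circ\phi)$ minimizes
\[
\mathcal D_\ep(u)+\lambda\|u\|_{L^2(\mu_\ep)}^2-2\langle f\circ\phi,u\rangle_{\mu_\ep}.
\]
It is bounded and has bounded energy. Let $u$ be a limit from Lemma~\ref{lem-compact}.

Degrees are bounded. So the sum of $|u_\ep(v)-u_\ep(\iota(y(v)))|^2$ over those $v$ within distance $K$ of $\iota(y(v))$ is at most $C_K\cE(u_\ep)$, and each leaf serves at most $C_K$ such $v$. Combine this with \eqref{near}, and approximate $u$ in $L^1_{\rm loc}(\mu_h)$ by continuous functions. We get $\langle u_\ep,\varphi\circ\phi\rangle_{\mu_\ep}\to\langle u,\varphi\rangle_{\mu_h}$ for all $\varphi\in C_c(\CC)$.

By Proposition~\ref{prop-hom}(i), $u$ lies in the domain of the form of LBM. By parts (i) and (ii) and the density of $\mathcal C$, it minimizes the limiting functional, and the minima converge. Hence $u=G_\lambda f$ and $\|u_\ep\|_{L^2(\mu_\ep)}\to\|u\|_{L^2(\mu_h)}$. This is strong convergence of resolvents in the sense of Kuwae and Shioya, and it implies strong convergence of the semigroups \cite[Theorem 2.4]{KS03}. By the Markov property, for $f_1,\dots,f_n\in C_c(\CC)$,
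\[
\int\Big|E_v\prod_if_i(\phi(X_{t_i}))-E^h_{\phi(v)}\prod_if_i(X_{t_i})\Big|^2\mu_\ep(dv)\to0 ,
\]
where $E^h_z$ is the expectation for LBM.

\step{Step 4: tightness.}
Start the walk from the normalized restriction of $\mu_\ep$ to $\phi^{-1}(B)$. Let $f\in\mathcal C$, let $f_\ep$ be as in Proposition~\ref{prop-hom}(ii), and put $u_\ep=\lambda G_\lambda^\ep f_\ep$. The process
\[
u_\ep(X_t)-\lambda\int_0^t(u_\ep-f_\ep)(X_s)\,ds
\]
is a martingale which is bounded on bounded time intervals. By Step 3, its finite-dimensional distributions converge to those of a continuous martingale. By \cite[Proposition 1.2]{Ald89} it converges in the Skorokhod topology. Thus $u_\ep(X)$ is tight, with continuous limits.

For any $v$, the capacity inequality bounds the probability that $\sup_{t\le T}|v(X_t)|>\rho$ by $Ce^T\rho^{-2}(\mathcal D_\ep(v)+\|v\|^2_{L^2(\mu_\ep)})$. Take $v=f_\ep-u_\ep$. Since $\mathcal D_\ep(u_\ep,\cdot)=\lambda\langle f_\ep-u_\ep,\cdot\rangle_{\mu_\ep}$, the bracket converges to the squared Dirichlet space norm of $f-\lambda G_\lambda f$. This tends to $0$ as $\lambda\to\infty$. Hence $f(\phi(X))$ is tight, with continuous limits, for each $f\in\mathcal C$.

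These functions separate points and LBM is conservative, so $\phi(X)$ is tight. By Markov's inequality, tightness holds uniformly over all starting vertices outside a set of arbitrarily small $\mu_\ep$-measure. Together with Step 3, this proves (iii). \qed

\end{document}
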